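\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\rz}{\mathbb{R}}
\newcommand{\px}{\mathcal{P}}
\newcommand{\tx}{\mathcal{T}}
\newcommand{\vx}{\mathcal{V}}
\newcommand{\ex}{\mathcal{E}}
\newcommand{\ax}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\indi}{\boldsymbol{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Leb}{Leb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{prediction}{Prediction}
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}

\begin{document}

\title{The Viana--Bray model is full replica symmetry breaking\\ throughout its spin glass phase}
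\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Ising spin glass on a sparse Erd\H{o}s--R\'enyi graph has full replica symmetry breaking at every average degree and every positive temperature below the critical one. For bounded symmetric couplings and no external field, the M\'ezard--Parisi formula determines a unique overlap distribution, and its support is a nondegenerate interval. In particular, no ansatz with finitely many steps gives the free energy. We show that the last statement also holds at zero temperature, and for the maximum cut at every average degree above one. The proof uses a reflection positivity property of the M\'ezard--Parisi functional and extends to random regular graphs of even degree.
\end{abstract}

\section{Introduction and main results}

\subsection{The Model and the M\'ezard--Parisi Solution}

Parisi's solution of the Sherrington--Kirkpatrick (SK) model breaks the symmetry between replicas at a continuum of scales. In that model each spin interacts with all the others. A basic question about the solution is whether its continuous hierarchy survives when a spin has only a few neighbors, as it does in a physical magnet or in a combinatorial optimization problem.

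The standard setting for this question is the model of Viana and Bray \cite{VB}. Fix $d>0$ and a bounded symmetric random variable $J$, normalized so that $\operatorname{ess\,sup}|J|=1$. The Hamiltonian is
\[
H_N(\sigma)=\sum_{e\le M_N}J_e\,\sigma_{i_e}\sigma_{j_e},\qquad \sigma\in\{-1,1\}^N,
\]
where $M_N$ is Poisson with mean $dN/2$, the indices $i_e,j_e$ are uniform on $[N]=\{1,\dots,N\}$, the $J_e$ are copies of $J$, and all of these are independent. Thus $d$ is the average degree. At inverse temperature $\beta<\infty$, the Gibbs measure $G_N$ is proportional to $e^{\beta H_N}$ and the free energy is
\[
F_N=\frac1{\beta N}\,\e\log\sum_\sigma e^{\beta H_N(\sigma)}.
\]
For $\beta=\infty$ we put $F_N=N^{-1}\e\max H_N$. We write $\theta=\tanh\beta J$, with $\theta=\sign J\in\{0,\pm1\}$ if $\beta=\infty$. The overlap of two configurations is $R_{1,2}=N^{-1}\sum_i\sigma^1_i\sigma^2_i$.

M\'ezard and Parisi \cite{MP01,MP03} proposed to compute $\lim F_N$ from a hierarchical random field. A \emph{state} $\mu$ of depth $k\ge0$, or $k$-RSB ansatz, consists of parameters $0<y_1<\dots<y_k<\beta$ and a measurable real function $h(\omega_0,\dots,\omega_k)$ of independent uniform variables on $[0,1]$. We call $\omega_j$ a variable of level $j$. Couplings and degrees always belong to level $0$. For a function $X$ of variables of levels $0,\dots,k$, set
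\begin{equation}\label{eq:T}
X_k=X,\qquad X_{j-1}=\frac1{y_j}\log\e_j\,e^{y_jX_j},\qquad \tx X=\e X_0,
\end{equation}
where $\e_j$ integrates all variables of level $j$. Let
\[
L(s,t)=\beta^{-1}\log(e^{\beta s}+e^{\beta t}),\qquad \ell(s)=L(s,-s),
\]
with $L=\max$ if $\beta=\infty$. The \emph{edge message} of $h$ is the pair
\begin{equation}\label{eq:w}
w_\sigma=\ell(h+\sigma J)-\ell(h),\qquad \sigma=\pm1 .
\end{equation}
Note that $|w_\sigma|\le1$. Let $w^1,w^2,\dots$ be independent copies of $w$ and let $D$ be Poisson with mean $d$. If $h'$ is the field of a state $\nu$ with the same parameters, built on independent variables, define
\begin{align*}
\vx(\mu)&=\tx L\Bigl(\sum_{i\le D}w^i_+,\sum_{i\le D}w^i_-\Bigr),\\
\ex(\mu,\nu)&=\tx\bigl[L(w_++h',\,w_--h')-\ell(h')\bigr].
\end{align*}
The expression in brackets equals $L(\ell(h+h')+J,\ell(h-h')-J)-\ell(h)-\ell(h')$, so $\ex$ is symmetric. The M\'ezard--Parisi functional and its infima are
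\[
\px(\mu)=\vx(\mu)-\frac d2\,\ex(\mu,\mu),\qquad \px_k=\inf_{\text{depth }k}\px(\mu),\qquad \px_*=\inf_k\px_k .
\]
Franz and Leone \cite{FL} and Panchenko and Talagrand \cite{PT} proved that $F_N\le\px_*$. The \emph{M\'ezard--Parisi formula}
\begin{equation}\label{eq:MP}
\lim_{N\to\infty}F_N=\px_*
\end{equation}
was recently established for $\beta<\infty$ in \cite{OAI} and by Panchenko \cite{P26}. It extends to $\beta=\infty$, since $F_N$ and $\px(\mu)$ differ from their zero temperature values by $O(1/\beta)$, uniformly in $N$ and $\mu$.

The formula does not say how many steps are needed. For $\beta<\infty$, put $y_0=0$ and $y_{k+1}=\beta$. The overlap function of a state is the nondecreasing step function
\[
q_\mu(x)=\e\bigl(\e[\tanh\beta h\mid\omega_0,\dots,\omega_j]\bigr)^2,\qquad y_j\le\beta x<y_{j+1}.
\]
This is the analogue of Parisi's order parameter $q(x)$. The overlap distribution described by $\mu$ is the image of Lebesgue measure on $[0,1)$ under $q_\mu$. Full replica symmetry breaking (FRSB) means that the optimal overlap distribution has an interval in its support. Guerra and Toninelli \cite{GT} located the critical temperature: the state $h=0$ is optimal if $d\,\e\theta^2<1$ and is not optimal if $d\,\e\theta^2>1$. For the second region, the physics literature \cite{VB,Mot,MP01,Pa17,Con} makes the following prediction.

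\begin{prediction}
If $d\,\e\theta^2>1$, then no finite number of steps is exact, and the model is FRSB.
\end{prediction}

For the SK model the corresponding statement is now known. Auffinger, Chen and Zeng \cite{ACZ} proved that infinitely many steps are needed at zero temperature. FRSB was established by Zhou \cite{Zhou} near the critical temperature, by Lopatto \cite{Lop1,Lop2} in the whole low temperature phase, and in \cite{Chen,OAI2} at zero temperature. These proofs use the Parisi PDE, which reduces the problem to one Gaussian cavity field. At finite degree there is no such equation, and the unknown is a measure on measures, iterated $k$ times. To our knowledge, it was not known for any fixed $d$ and $\beta$ that infinitely many steps are needed.

\subsection{Main Results}

We prove the prediction at every degree. Call a sequence of states, of arbitrary depths, \emph{minimizing} if $\px(\mu_n)\to\px_*$.

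\begin{theorem}\label{th:frsb}
Let $\beta<\infty$ and $d\,\e\theta^2>1$. There is a continuous nondecreasing function $q:[0,1]\to[0,1]$ with $q(0)=0<q(1)$ such that every minimizing sequence satisfies
\[
\lim_{n\to\infty}q_{\mu_n}(x)=q(x)\qquad\text{for all }x\in[0,1).
\]
Thus the overlap distributions of all minimizing sequences have the same limit, and its support is the interval $[0,q(1)]$.
\end{theorem}

Our second result includes zero temperature, where the hypothesis reads $d\,\p(J\ne0)>1$. This is the condition for the interaction graph to have a giant component.

\begin{theorem}\label{th:inf}
Let $\beta\le\infty$ and $d\,\e\theta^2>1$. Then $\px_k>\px_*$ for every $k\ge0$.
\end{theorem}

Theorem \ref{th:frsb} has a consequence for the unperturbed Gibbs measure: the overlap can be fixed anywhere in an interval at no cost in free energy.

\begin{proposition}\label{prop:gibbs}
In the setting of Theorem \ref{th:frsb}, for any $u\in[-q(1),q(1)]$ and $\eps>0$,
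\[
\frac1N\log G_N^{\otimes2}\bigl(|R_{1,2}-u|<\eps\bigr)\longrightarrow0\qquad\text{in probability}.
\]
\end{proposition}

Next let $\mathrm{MC}_N$ be the size of the maximum cut of the graph with edges $\{i_e,j_e\}$, $e\le M_N$. Define $\px_k^{\rm af}$ in the same way as $\px_k$, with $J\equiv-1$ and $\beta=\infty$. The best $k$-RSB upper bound on $\e\,\mathrm{MC}_N/N$ is $d/4+\px_k^{\rm af}/2$. None of these bounds is sharp.

\begin{corollary}\label{cor:cut}
For every $d>1$ and $k\ge0$,
\[
\limsup_{N\to\infty}\frac{\e\,\mathrm{MC}_N}N<\frac d4+\frac12\px_k^{\rm af}.
\]
\end{corollary}

Finally, replacing $D$ by the constant $d$ gives the functional of the spin glass on a random $d$-regular graph. This is the Bethe lattice spin glass of \cite{MP01}, for which the interpolation bounds were proved in \cite{FLT,LO}.

\begin{theorem}\label{th:reg}
Let $D\equiv d$ and replace the hypothesis $d\,\e\theta^2>1$ by $(d-1)\e\theta^2>1$. Then Theorems \ref{th:frsb} and \ref{th:inf} hold for every even $d\ge4$. They also hold for $d=3$ when $\beta<\infty$.
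\end{theorem}

\begin{remark}
Among our proofs, only that of Proposition \ref{prop:gibbs} uses the lower bound in \eqref{eq:MP}. The relation between maximum cuts and the SK model as $d\to\infty$ was found in \cite{DMS}. See \cite{CLMS,Har} for bounds with finitely many steps on cuts of regular graphs.
\end{remark}

\begin{remark}
We do not prove that $q$ is smooth, or that the law of $R_{1,2}$ under $\e G_N^{\otimes2}$ converges. We also do not treat an external field or odd degrees $d\ge5$. In those two cases the fourth derivative used below is no longer given by a squared norm.
\end{remark}

\subsection{Our Approach}

Messages can be added, so their laws generate a commutative algebra under convolution. We show that the free energy of one Ising spin is a negative definite function on this algebra, with the spin flip as involution. Since $\ex$ is bilinear, it follows that along any segment of states $\mu_t=(1-t)\mu+t\nu$,
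\[
\frac{d^4}{dt^4}\px(\mu_t)\le-c\,\|a^2\|^2 .
\]
Here $a$ is the difference of the two laws of edge messages, and $\|\cdot\|$ is a Hilbert seminorm. A function with negative fourth derivative cannot attain its minimum at two distinct critical points. Hence two almost optimal states are close, with bounds that do not depend on their depths.

We apply this to an almost optimal state and a copy of it whose parameters $y_j$ are shifted by $\eps$. The shift raises $\px$ by $o(\eps)$. If $q$ had a jump, the two overlap functions would differ by a constant on a set of measure of order $\eps$, and the closeness estimate rules this out. At zero temperature we shift only the last parameter and show that the last level can be removed.

The use of an involution to obtain an inner product, and the iteration in Lemma \ref{lem:rp}, are classical in reflection positivity \cite{FILS} and in harmonic analysis on semigroups \cite{BCR}. A Gaussian relative of our inequality at second order, the convexity of the cascade transform of a centered Ising spin, is used by Chen, Issa and Mourrat \cite{CIM}. Our fourth derivative plays the part of the third derivative of the self-consistency function in the gap exclusion arguments for the SK model \cite{Zhou,Lop1}. The idea of perturbing the last level at zero temperature comes from \cite{ACZ}.

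\section{Rigidity of almost optimal states}

Inserting a level on which $h$ does not depend changes neither $\px$ nor $q_\mu$. So any finite set of states can be given common parameters, and we do this without comment. Write
\[
\Delta(\mu)=\px(\mu)-\px_*\ge0,\qquad [\nu-\mu]^2=2\ex(\mu,\nu)-\ex(\mu,\mu)-\ex(\nu,\nu).
\]
The second quantity is nonnegative by Lemma \ref{lem:rp} below. We consider numbers $\eps_n\in(0,1]$ and states $\mu_n,\nu_n$, of arbitrary depths, such that
\begin{equation}\label{eq:H}
\Delta(\mu_n)+\Delta(\nu_n)=o(\eps_n),\qquad [\nu_n-\mu_n]^2=O(\eps_n).
\end{equation}

\begin{theorem}\label{th:rigid}
If $\beta<\infty$ and \eqref{eq:H} holds, then for every $\delta>0$,
\[
\Leb\{x\in[0,1):|q_{\nu_n}(x)-q_{\mu_n}(x)|>\delta\}=o(\eps_n).
\]
\end{theorem}

In the rest of this section $\beta=\infty$ is allowed unless it is excluded explicitly.

\subsection{Probabilistic representation of $\px$}

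Fix the parameters $y_j$. Take the distribution of $h$ in $\omega_k$, then the distribution of the result in $\omega_{k-1}$, and continue down to $\omega_0$. This gives an element of $\Pr^{k+1}(\rz)$, where $\Pr$ denotes the space of Borel probability measures. We call it the \emph{law} of $h$ and identify a state with its law. Every element of $\Pr^{k+1}(\rz)$ arises in this way. A convex combination of laws is realized by tossing a coin at level $0$, so $\ex$ extends to a bilinear form.

A \emph{message} is an $\rz^2$-valued function $w=(w_+,w_-)$ of $(\omega_0,\dots,\omega_k)$ that is bounded by an integrable function of $\omega_0$. Its law is defined in the same way. Let $\ax$ be the real linear span of the laws of messages. For laws $b,b'$ of messages $w,w'$ built on independent variables, let
\[
bb'=\text{the law of }w+w',\qquad \bar b=\text{the law of }(w_-,w_+),\qquad f(b)=\tx L(w).
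\]
Extended by linearity, these make $\ax$ a commutative algebra with an involution and a linear functional satisfying $f(\bar b)=f(b)$. Its unit $1$ is the law of the zero message. Let $K\mu$ be the law of the edge message \eqref{eq:w}. The map $K$ is linear, and $\overline{K\mu}=K\mu$ because $J$ is symmetric. With $\psi(z)=\e z^D=e^{d(z-1)}$,
\begin{equation}\label{eq:Palg}
\px(\mu)=f(\psi(K\mu))-\frac d2\,\ex(\mu,\mu).
\end{equation}

Let $s(\omega_0,\dots,\omega_k)$ be bounded given $\omega_0$, and define $s_j$ as in \eqref{eq:T}. We say that the variables are \emph{$s$-tilted} if $\omega_j$, for $j\ge1$, has conditional density $e^{y_j(s_j-s_{j-1})}$ given the earlier ones. Induction on the levels gives
\begin{equation}\label{eq:tilt}
\tx(s+X)=\tx s+\tx^{(s)}X,
\end{equation}
where $\tx^{(s)}$ is formed with the tilted conditional expectations. If $s$ and $s'$ depend on independent families of variables, then tilting by $s+s'$ tilts the two families separately and leaves them independent.

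For a message $w$ with law $b$, let $\hat b$ be the state with field $(w_+-w_-)/2$ and $L(w)$-tilted variables. If $h$ denotes this field, then $w_\sigma=L(w)+\sigma h-\ell(h)$. So \eqref{eq:tilt} gives
\begin{equation}\label{eq:cav}
f(b\cdot K\nu)=f(b)+\ex(\hat b,\nu).
\end{equation}
The \emph{cavity map} is $\Phi\mu=\hat b$, where $b=\psi'(K\mu)/d$.

For two states $\mu,\nu$ we use the notation
\begin{equation}\label{eq:seg}
\eta=\nu-\mu,\qquad a=K\eta,\qquad \mu_t=\mu+t\eta,\qquad b_t=K\mu_t,\qquad p(t)=\Delta(\mu_t),
\end{equation}
for $0\le t\le1$. On a product of $n$ laws of edge messages, $f$ is $O(n+1)$. Hence the series in \eqref{eq:Palg} may be differentiated term by term, and \eqref{eq:cav} yields
\begin{equation}\label{eq:der}
p'=d\,\ex(\Phi\mu_t-\mu_t,\eta),\qquad p''=f(a^2\psi''(b_t))+d[\eta]^2,\qquad p^{(4)}=f(a^4\psi^{(4)}(b_t)).
\end{equation}

Suppose now that $\beta<\infty$. Let $(v_\alpha)_{\alpha\in\mathbb N^k}$ be the Ruelle probability cascade with parameters $y_j/\beta$. Let $\alpha^1,\alpha^2,\dots$ be independent samples from it, and let $\la\cdot\ra$ denote the average over them. Their \emph{genealogy} is the array $\tau=(\alpha^i\wedge\alpha^{i'})$ of the depths of their last common ancestors. Attach independent uniform variables to the vertices of the tree, with $\omega_0$ at the root, and write $s^\alpha$ for the value of $s$ along the path to $\alpha$. We use three standard facts, applied conditionally on $\omega_0$; see \cite{BS}, \cite{PT07} and \cite[Chapters 2 and 4]{P13}.
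\begin{enumerate}
\item[(R1)] $\p(\alpha^1\wedge\alpha^2=j)=(y_{j+1}-y_j)/\beta$ for $0\le j\le k$.
\item[(R2)] $\tx s=\beta^{-1}\e\log\sum_\alpha v_\alpha e^{\beta s^\alpha}$.
\item[(R3)] Sample the $\alpha^i$ from the weights proportional to $v_\alpha e^{\beta s^\alpha}$. Then $\tau$ and the variables along the sampled paths have the same joint distribution as when the $\alpha^i$ are sampled from $(v_\alpha)$ and the variables on the tree are $s$-tilted and independent of $(v_\alpha)$.
\end{enumerate}
For a state $\mu$, put $m=\tanh\beta h$. For a finite set $A\subset\mathbb N$, define the multi-overlap
\[
Q_A(\mu)=\e\Bigl[\prod_{i\in A}m^{\alpha^i}\Bigm|\tau\Bigr],\qquad Q_n=Q_{[n]}.
\]
It depends only on the genealogy of the samples in $A$. For the law $b$ of a message, set $Q_A(b)=Q_A(\hat b)$. We extend both definitions linearly. On the event $\alpha^1\wedge\alpha^2=j$ we have $Q_2(\mu)=q_\mu(y_j/\beta)$.

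An edge message satisfies $e^{\beta w_\sigma}=(1+\sigma\theta m)\cosh\beta J$. In particular $L(w)$ depends only on $J$ and produces no tilt. Therefore
\begin{equation}\label{eq:QK}
Q_A(K\mu)=\e\theta^{|A|}\,Q_A(\mu).
\end{equation}
By (R2), $\beta\ex(\mu,\nu)=\e\log\cosh\beta J+\e\log(1+\theta\la mm'\ra)$, where $m'=\tanh\beta h'$. Since $\e\la mm'\ra^n=\e Q_n(\mu)Q_n(\nu)$, we obtain
\begin{equation}\label{eq:edge}
\beta\ex(\mu,\nu)=\e\log\cosh\beta J-\sum_{n\ge1}c_n\,\e Q_n(\mu)Q_n(\nu),\qquad c_n=\frac{\e(-\theta)^n}n\ge0 .
\end{equation}

\subsection{Some auxiliary lemmas}

The first lemma is the source of all the signs in the proof. Let $\ax_0$ be the set of elements of $\ax$ with total mass zero.

\begin{lemma}[Reflection positivity]\label{lem:rp}
The symmetric bilinear form $(a,a')=-f(a\overline{a'})$ is positive semidefinite on $\ax_0$. Its seminorm satisfies $\|ab\|\le\|a\|$ for every law $b$. For every linear combination $\eta$ of states with total mass zero,
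\[
[\eta]^2:=-\ex(\eta,\eta)\ge\|K\eta\|^2 .
\]
If $\beta<\infty$, then
\begin{equation}\label{eq:norms}
\|a\|^2=\frac1\beta\sum_{n\ge1}\frac1n\,\e Q_n(a)^2,\qquad [\eta]^2=\frac1\beta\sum_{n\ge1}c_n\,\e Q_n(\eta)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta<\infty$, and let $w,w'$ be independent messages with laws $b,b'$. Write $e^{\beta w_\sigma}=e^{\beta L(w)}(1+\sigma m)/2$, and likewise for $w'$. Then
\[
\sum_{\sigma=\pm1}e^{\beta(w_\sigma+w'_{-\sigma})}=e^{\beta(L(w)+L(w'))}\,\frac{1-mm'}2 .
\]
Apply (R2), and then (R3) with $s=L(w)+L(w')$. With tilted variables in the cascade average, we get
\[
\beta\bigl(f(b\overline{b'})-f(b)-f(b')\bigr)+\log2=\e\log(1-\la mm'\ra)=-\sum_{n\ge1}\frac1n\,\e Q_n(b)Q_n(b').
\]
The series converges absolutely, because $|w_\pm|\le M$ implies $|m|\le\tanh\beta M\le1-e^{-2\beta M}$. When this identity is extended bilinearly to $\ax_0$, the terms $f(b)$, $f(b')$ and $\log2$ cancel. This proves the first formula in \eqref{eq:norms}. The second follows from \eqref{eq:edge}. The inequality $\|K\eta\|\le[\eta]$ follows from \eqref{eq:QK}, since $(\e\theta^n)^2\le nc_n$.

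As $\beta\to\infty$, the functions $L$ and $\ell$ converge uniformly. So, with the parameters $y_j$ fixed, positivity and the inequality $\|K\eta\|\le[\eta]$ pass to $\beta=\infty$.

Finally let $b$ be a law and put $r_n=(a,a(b\bar b)^n)$. Then $r_1=\|ab\|^2$, and the Cauchy--Schwarz inequality gives $r_n\le\|a\|\,r_{2n}^{1/2}$. For a fixed law $b'$, the difference $f(b'b'')-f(b'')$ is bounded uniformly over laws $b''$, since $L$ and $\tx$ are monotone and commute with the addition of constants. As $a\bar a$ has mass zero, the sequence $(r_n)$ is therefore bounded. Iterating the inequality along the powers of two gives $r_1\le\|a\|^2$.
\end{proof}

An almost optimal state almost solves the cavity equation.

\begin{lemma}\label{lem:cav}
There is a constant $C$, depending only on $d$, such that $[\Phi\mu-\mu]^2\le C\Delta(\mu)$ for every state. In the notation \eqref{eq:seg},
\begin{equation}\label{eq:lip}
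|p'(t)|\le C\sqrt{p(t)}\,[\eta],\qquad \bigl|\sqrt{\Delta(\nu)}-\sqrt{\Delta(\mu)}\bigr|\le C[\eta].
\end{equation}
\end{lemma}

\begin{proof}
Since $\bar a=a$ and $\psi''(b_t)/\psi''(1)$ is a law, Lemma \ref{lem:rp} and \eqref{eq:der} give $p''\le C_0[\eta]^2$ with $C_0=\psi''(1)+d$. Take $\nu=\Phi\mu$. Then $p'(0)=-d[\eta]^2$, so
\[
0\le p(d/C_0)\le\Delta(\mu)-\frac{d^2}{2C_0}[\Phi\mu-\mu]^2 .
\]
For general $\nu$, apply this bound to $\mu_t$ and use the Cauchy--Schwarz inequality in the formula for $p'$. This proves the first inequality in \eqref{eq:lip}. The second follows by integration.
\end{proof}

We next estimate the cost of two perturbations. We use Lemma \ref{lem:app} in the appendix, which controls the dependence of $\tx$ on its parameters uniformly in the depth. For the term $\vx$ it is applied conditionally on $D$, and the resulting constants $Ce^{CD}$ are integrable.

\begin{lemma}\label{lem:pert}
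Let $0<\eps<\min(1,\beta)$ and $\Delta(\mu)\le\eps^2$. Let $\nu$ be obtained from $\mu$ in one of the following ways.
\begin{enumerate}
\item[(a)] Keep $h$ and replace $y=(y_j)$ by $y+z$, where $\|z\|_\infty\le\eps$ and both $y+z$ and $y-z$ are strictly increasing sequences in $(0,\beta)$.
\item[(b)] Multiply $h$ by an independent uniform sign, placed at a level with parameter $\eps$.
\end{enumerate}
Then $\Delta(\nu)\le C\eps^{3/2}$ and $[\nu-\mu]^2\le C\eps$. The constant $C$ depends only on $d$, $\beta$ and an upper bound for the parameters.
\end{lemma}

\begin{proof}
Since $J$ is symmetric, multiplying $h$ by a uniform sign of level $0$ changes neither $K\mu$ nor $\ex(\mu,\cdot)$. So in both cases $\ex(\mu,\nu)$ and $\ex(\nu,\nu)$ arise from $\ex(\mu,\mu)$ by moving parameters by at most $\eps$. Lemma \ref{lem:app}(i) gives $[\eta]^2\le C\eps$.

In case (a), let $\nu^-$ be the state with parameters $y-z$. By Lemma \ref{lem:app}(ii),
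\[
\Delta(\nu)\le\Delta(\nu)+\Delta(\nu^-)\le2\Delta(\mu)+C\eps^2 .
\]

In case (b), the integrand of $\vx(\nu)$ depends on $D$ signs and is unchanged when all of them are flipped. Its Fourier--Walsh coefficients therefore vanish on sets of odd size, and this remains true after other variables are integrated out. A nonempty set of even size has at least two elements. In the notation of Lemma \ref{lem:app}(iii), this gives
\[
\tx^{[D]}-\tx^{\emptyset}\le\frac12\sum_{i\le D}\bigl(\tx^{\{i\}}-\tx^\emptyset\bigr)+Ce^{CD}\eps^2 .
\]
Averaging over $D$ and using \eqref{eq:cav}, we find
\[
\vx(\nu)-\vx(\mu)\le\frac12f(a\,\psi'(K\mu))+C\eps^2=\frac d2\,\ex(\Phi\mu,\eta)+C\eps^2 .
\]
The integrand of $\ex(\nu,\nu)$ is an even function of two signs. Only the set $\{1,2\}$ contributes in Lemma \ref{lem:app}(iii), so $\ex(\nu,\nu)-\ex(\mu,\mu)=\ex(\mu,\eta)+O(\eps^2)$. By Lemma \ref{lem:cav},
\[
\px(\nu)-\px(\mu)\le\frac d2\,\ex(\Phi\mu-\mu,\eta)+C\eps^2\le C\sqrt{\eps\Delta(\mu)}+C\eps^2\le C\eps^{3/2}.\qedhere
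\]
\end{proof}

The last lemma is the known instability of the paramagnetic state \cite{GT}. We include a proof that covers all the cases we need. Let $\delta_s$ be the state with constant field $s$.

\begin{lemma}\label{lem:para}
If $\psi''(1)\,\e\theta^2>d$, then $\Delta(\delta_0)>0$.
\end{lemma}

\begin{proof}
Take $\mu=\delta_0$ and $\nu=\delta_s$ with $s>0$. Since $\Phi\delta_0=\delta_0$, we have $p'(0)=0$. The edge message of $\delta_0$ has $w_+=w_-$, so $p''(0)=\psi''(1)f(a^2)+d[\eta]^2$. If $\beta<\infty$ and $m=\tanh\beta s$, then
\[
\beta p''(0)=\psi''(1)\,\e\log(1+\theta_1\theta_2m^2)-d\,\e\log(1+\theta m^2)=\frac{m^4}2\,\e\theta^2\bigl(d-\psi''(1)\e\theta^2\bigr)+O(m^8),
\]
where subscripts denote independent copies. If $\beta=\infty$, then
\[
p''(0)=-\psi''(1)\,\e\min(|J_1|,|J_2|,s)+d\,\e\min(|J|,s)=s\,\e\theta^2\bigl(d-\psi''(1)\e\theta^2\bigr)+o(s).
\]
In both cases $p''(0)<0$ for small $s$, so $\delta_0$ is not optimal.
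\end{proof}

\subsection{Proof of Theorem \ref{th:rigid}}

We first bound the convolution square of the difference between the two laws of edge messages.

\begin{proposition}\label{prop:sq}
Let $\beta\le\infty$, assume \eqref{eq:H}, and put $a_n=K(\nu_n-\mu_n)$. Then $\|a_n^2\|^2=o(\eps_n)$.
\end{proposition}

\begin{proof}
We drop the index $n$ and use the notation \eqref{eq:seg}. The element $g_t=e^{d(b_t-1)/2}$ is a law, $\bar g_t=g_t$, and $\psi^{(4)}(b_t)=d^4g_t^2$. Hence
\[
p^{(4)}(t)=-d^4\|a^2g_t\|^2 .
\]
The inverse $g_t^{-1}=e^{d/2}\bigl(\cosh(db_t/2)-\sinh(db_t/2)\bigr)$ is a linear combination of two laws, and the absolute values of the two coefficients add up to $e^d$. By Lemma \ref{lem:rp}, $\|a^2\|\le e^d\|a^2g_t\|$. Thus
\begin{equation}\label{eq:four}
p^{(4)}(t)\le-d^4e^{-2d}\|a^2\|^2 .
\end{equation}
On the other hand, four integrations by parts give
\begin{equation}\label{eq:herm}
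-\frac1{24}\int_0^1t^2(1-t)^2p^{(4)}(t)\,dt=\frac{p(0)+p(1)}2+\frac{p'(0)-p'(1)}{12}-\int_0^1p(t)\,dt .
\end{equation}
By \eqref{eq:H} and \eqref{eq:lip}, each of $p(0),p(1),p'(0),p'(1)$ is $o(\eps)$. Since $p\ge0$, the right side of \eqref{eq:herm} is at most $o(\eps)$. Now use \eqref{eq:four}.
\end{proof}

To pass from $a_n^2$ to $a_n$, we introduce moments that are multiplicative under convolution.

\begin{proof}[\bf Proof of Theorem \ref{th:rigid}]
For a message $w$ with law $b$, let
\[
m=\tanh\frac{\beta(w_+-w_-)}2,\qquad \rho=e^{\beta(w_--w_+)}=\frac{1-m}{1+m}.
\]
Define $\Lambda_A(b)=\e[\prod_{i\in A}\rho^{\alpha^i}\mid\tau]$, where the variables are now $w_+$-tilted, and extend $\Lambda_A$ linearly. When independent messages are added, their functions $\rho$ multiply and their tilted variables stay independent. Therefore
\begin{equation}\label{eq:mult}
\Lambda_A(bb')=\Lambda_A(b)\Lambda_A(b')\qquad\text{for all }b,b'\in\ax .
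\end{equation}
Let $A\subset[r]$, and let $g$ be a function of the genealogy of the first $r$ samples. We have $e^{\beta w_+}=e^{\beta L(w)}(1+m)/2$ and $e^{\beta L(w)}=e^{\beta w_+}(1+\rho)$. Applying (R3) with $s=w_+$ and with $s=L(w)$, we obtain
\begin{align}
\e\,g\Lambda_A(b)&=\e\,\frac{\bigl\la g\prod_{i\in A}(1-m^{\alpha^i})\prod_{i\in[r]\setminus A}(1+m^{\alpha^i})\bigr\ra}{\la1+m\ra^r},\label{eq:g1}\\
\e\,gQ_A(b)&=\e\,\frac{\bigl\la g\prod_{i\in A}(1-\rho^{\alpha^i})\prod_{i\in[r]\setminus A}(1+\rho^{\alpha^i})\bigr\ra}{\la1+\rho\ra^r}.\label{eq:g2}
\end{align}
On the right sides, the variables are $L(w)$-tilted in \eqref{eq:g1} and $w_+$-tilted in \eqref{eq:g2}.

Let $W_n=\{|Q_2(a_n)|>\delta\,\e\theta^2\}$, an event for the cascade associated with the pair $\mu_n,\nu_n$. By (R1) and \eqref{eq:QK}, $\p(W_n)$ is the Lebesgue measure in the theorem. Suppose that $\p(W_n)\ge c\,\eps_n$ along a subsequence, for some $c>0$. Call a sequence $(e_n)$ \emph{$Q$-null} if
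\[
\e\bigl[|Q_A(e_n)|\bigm|W_n\bigr]\to0\qquad\text{for every finite }A
\]
along this subsequence. Define \emph{$\Lambda$-null} in the same way.

We claim that the two properties are equivalent for $e_n=a_n$ and for $e_n=a_n^2$. In both cases $e_n$ is a combination, with bounded coefficients, of at most three laws of messages with $|w_\pm|\le2$. For such messages, $1+m$ and $1+\rho$ lie in a fixed compact subinterval of $(0,\infty)$. Fix $A\subset[r]$ with $r\ge2$, and fix $\gamma>0$. In \eqref{eq:g1}, take $g=\indi_{W_n}\sign\Lambda_A(e_n)$ and replace $\la1+m\ra^{-r}$ by a polynomial in $\la m\ra$. By the Weierstrass theorem, the polynomial can be chosen independently of $n$ so that the total error is at most $\gamma\,\p(W_n)$. Write the powers of $\la m\ra$ with new samples and expand the products. This gives
\[
\e\bigl[|\Lambda_A(e_n)|\bigm|W_n\bigr]\le\gamma+C\sum_{B\subset[r']}\e\bigl[|Q_B(e_n)|\bigm|W_n\bigr],
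\]
where $C$ and $r'$ depend only on $\beta$, $r$ and $\gamma$. So $Q$-null implies $\Lambda$-null. The same argument with \eqref{eq:g2} proves the converse.

By \eqref{eq:norms} and Proposition \ref{prop:sq},
\begin{equation}\label{eq:Qsmall}
\e Q_A(a_n^2)^2=o(\eps_n)\qquad\text{for every finite }A .
\end{equation}
Since $\p(W_n)\ge c\,\eps_n$, the sequence $(a_n^2)$ is $Q$-null, and hence $\Lambda$-null. By \eqref{eq:mult}, $\Lambda_A(a_n^2)=\Lambda_A(a_n)^2$. So $(a_n)$ is $\Lambda$-null, and hence $Q$-null. This contradicts the definition of $W_n$.
\end{proof}

\begin{remark}
The proof works with any even $Q_r$ in place of $Q_2$. With $\eps_n=1$, it shows that all even multi-overlaps of two minimizing sequences agree asymptotically.
\end{remark}

\section{Proofs of main results}

\begin{proof}[\bf Proof of Theorem \ref{th:frsb}]
Let $(\mu_n)$ be minimizing. By Helly's theorem, we may pass to a subsequence along which $q_{\mu_n}$ converges pointwise on $[0,1)$ to a nondecreasing function $q$.

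Suppose that $\kappa=q(x_0+)-q(x_0-)>0$ for some $x_0\in(0,1)$. For small $\eps$, the maps
\[
\phi_\pm(x)=x\pm\eps x(1-x)/\beta
\]
are increasing bijections of $[0,1]$. Let $\nu_n$ be obtained from $\mu_n$ by replacing each $y_j$ with $\beta\phi_+(y_j/\beta)$. Then $q_{\nu_n}=q_{\mu_n}\circ\phi_+^{-1}$. For $x_0<x<\phi_+(x_0)$, we have
\[
\lim_{n\to\infty}\bigl(q_{\mu_n}(x)-q_{\nu_n}(x)\bigr)=q(x)-q(\phi_+^{-1}(x))\ge\kappa .
\]
So we can choose $n=n(\eps)$ with $\Delta(\mu_n)\le\eps^2$ and
\[
\Leb\{|q_{\mu_n}-q_{\nu_n}|>\kappa/2\}\ge\frac{x_0(1-x_0)}{2\beta}\,\eps .
\]
By Lemma \ref{lem:pert}(a), these pairs satisfy \eqref{eq:H} as $\eps\to0$. This contradicts Theorem \ref{th:rigid}.

Suppose next that $\kappa=q(0+)>0$. Define $\nu_n$ from $\mu_n$ as in Lemma \ref{lem:pert}(b). Then $q_{\nu_n}=0$ on $[0,\eps/\beta)$, while $q\ge\kappa$ on $(0,1)$. We reach the same contradiction. Thus $q$ is continuous on $[0,1)$ and $q(0)=0$. Set $q(1)=q(1-)$.

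Theorem \ref{th:rigid} with $\eps_n=1$ shows that any two such limits, from the same or from different minimizing sequences, agree almost everywhere. They are continuous, so they are equal. This proves the convergence.

Finally, suppose that $q\equiv0$. For even $r\ge2$ and any state, $\e Q_r(\mu)^2=\e\la mm'\ra^r\le\e Q_2(\mu)^2$, where $m'$ is an independent copy of $m$. Also $\sum_rc_r<\infty$, and $c_r=0$ for odd $r$. By \eqref{eq:norms},
\[
[\mu_n-\delta_0]^2\le C\int_0^1q_{\mu_n}(x)^2\,dx\longrightarrow0 .
\]
Then \eqref{eq:lip} gives $\Delta(\delta_0)=0$, which contradicts Lemma \ref{lem:para}. Hence $q(1)>0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th:inf}]
Let $\beta<\infty$. If $\px_k=\px_*$, then the function $q$ of Theorem \ref{th:frsb} is a pointwise limit of functions with at most $k+1$ values. It then has at most $k+1$ values, which is impossible.

Now let $\beta=\infty$, and suppose that $k$ is the smallest integer with $\px_k=\px_*$. Truncating $h$ to $[-1,1]$ does not change the edge message. By the symmetry of $\ex$, it does not change $\px$ either. So we assume $|h|\le1$.

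\smallskip
\emph{Step 1: the infimum is attained.} Consider a state of depth $k\ge1$ and write $y=y_k$. Put $n_\sigma(h)=\sigma h-|h|$. The integrands of $\vx$ and $\ex$ both have the form
\[
X=\max_{\sigma\in\{-1,1\}^r}\Bigl(g(\sigma)+\sum_{i\le r}n_{\sigma_i}(h^i)\Bigr).
\]
For $\vx$ we have $r=D$ and $g=|\sum_iJ_i\sigma_i|$, and for $\ex$ we have $r=2$ and $g=J\sigma_1\sigma_2$. Let $n'_\sigma=y^{-1}\log\e_ke^{yn_\sigma(h)}$ and $h'=(n'_+-n'_-)/2$. Comparing the maximum with a sum shows that $X_{k-1}$ is within $r\log2/y$ of the same maximum with $n'$ in place of $n$. Moreover,
\[
n'_\sigma-n_\sigma(h')=\max(n'_+,n'_-)\in[-y^{-1}\log2,\,0].
\]
Thus $h'$ defines a state of depth $k-1$ whose value differs from the original one by at most $C/y$. Since $\px_{k-1}>\px_*$, the parameters stay bounded along a minimizing sequence of depth $k$.

The space $\Pr^{k+1}([-1,1])$ is compact. Extend $\px$ to $0\le y_1\le\dots\le y_k$, reading a step of \eqref{eq:T} with $y_j=0$ as an expectation. By induction on the levels, and dominated convergence in $D$ and the couplings, $\px$ is jointly continuous in the parameters and the law. So a minimizer $\mu$ exists, also when $k=0$. Its parameters are positive and distinct, because otherwise two levels could be merged.

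\smallskip
\emph{Step 2: the case $k\ge1$.} Let $\nu$ be obtained from $\mu$ by replacing $y=y_k$ with $y'=y+\eps$. Lemma \ref{lem:pert}(a) and Proposition \ref{prop:sq} give $\|a^2\|^2=o(\eps)$ as $\eps\to0$.

We test $a^2$ against messages that freeze the spin. Let $\xi$ be a uniform sign, and consider the message $-\lambda\indi\{\sigma\ne\xi\}$ with $\lambda>0$. Call its law $\chi$ if $\xi$ has parameter $y$, and $\chi'$ if $\xi$ has parameter $y'$. Both laws are invariant under the involution, and
\[
f(\chi^2)=\frac1y\log\frac{1+e^{-y\lambda}}2,\qquad f(\chi\chi')=f(\chi'^2)=\frac1{y'}\log\frac{1+e^{-y'\lambda}}2 .
\]
So $\|\chi-\chi'\|^2\to(1/y-1/y')\log2=O(\eps)$ as $\lambda\to\infty$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:probe}
\limsup_{\lambda\to\infty}\bigl|f(a^2\chi)-f(a^2\chi')\bigr|=o(\eps).
\end{equation}

To compute the left side, expand $a^2=\sum_{S\subset\{1,2\}}(-1)^{|S|}(K\mu)^{|S|}(K\nu)^{2-|S|}$. Each term is the law of the sum of two independent edge messages $w^1,w^2$. The variable $\omega^i_k$ has parameter $t_i=y$ if $i\in S$, and $t_i=y'$ otherwise. Fix the variables of the levels below $k$. For $\lambda>4$, the maximum over the spin is attained at $\sigma=\xi$. Put
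\[
Z_t=\frac12\sum_{\sigma=\pm1}e^{t(w^1_\sigma+w^2_\sigma)},\qquad U=\frac1y\log\e_kZ_y .
\]
After the variables with parameters $y'$ and $y$ are integrated out, the terms with $\chi$ and with $\chi'$ become, respectively,
\[
U_S=\frac1y\log\frac12\sum_{\sigma=\pm1}\prod_{i=1}^2\bigl(\e_ke^{t_iw^i_\sigma}\bigr)^{y/t_i},\qquad U'_S=\frac1y\log\e_S\bigl(\e_{S^c}Z_{y'}\bigr)^{y/y'},
\]
where $\e_S$ integrates $(\omega_k^i)_{i\in S}$. All of these equal $U+O(\eps)$. Here and below, the error terms are uniform in the variables that were fixed. Since $U_S$ is a smooth function of $(t_1,t_2)$, we have $\sum_S(-1)^{|S|}U_S=O(\eps^2)$.

Let $\pi$ be the probability measure on $[0,1]^2$ with density proportional to $Z_y$. Let $I_S$ be the relative entropy of its $S$-marginal with respect to Lebesgue measure. Expanding in the exponent $y/y'=1-\eps/y'$ gives
\[
U'_S=U'_\emptyset-\frac{\eps}{y^2}I_S+O(\eps^2).
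\]
For the remaining levels, \eqref{eq:tilt} shows that $\tx(U+X)=\tx U+\tilde\e X+O(\|X\|_\infty^2)$, where $\tilde\e$ is the $U$-tilted expectation. Therefore, for $\lambda>4$,
\[
f(a^2\chi)-f(a^2\chi')=\frac\eps{y^2}\,\tilde\e\bigl(I_{\{1,2\}}-I_{\{1\}}-I_{\{2\}}\bigr)+O(\eps^2).
\]
The quantity in parentheses is the mutual information of $\pi$. It is nonnegative and does not depend on $\eps$, and $\tilde\e$ has a positive density. By \eqref{eq:probe}, $\pi$ is almost surely a product measure.

Let $\pi^i_\sigma$ be the probability measure with density proportional to $e^{yw^i_\sigma}$. Then $\pi=\sum_\sigma p_\sigma\,\pi^1_\sigma\otimes\pi^2_\sigma$ with $p_\pm>0$. The difference between $\pi$ and the product of its marginals is
\[
p_+p_-\,(\pi^1_+-\pi^1_-)\otimes(\pi^2_+-\pi^2_-).
\]
So almost surely $\pi^1_+=\pi^1_-$ or $\pi^2_+=\pi^2_-$. Under the original measure these two events are independent and equally likely, so each has probability one. This means that
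\[
w_+-w_-=2\sign(Jh)\min(|J|,|h|)
\]
almost surely does not depend on $\omega_k$. Since $J$ is independent of $h$ and $|h|\le1=\operatorname{ess\,sup}|J|$, neither does $h$. Then $\px_{k-1}=\px_*$, a contradiction.

\smallskip
\emph{Step 3: the case $k=0$.} Define $\nu$ as in Lemma \ref{lem:pert}(b). Again $\|a^2\|^2=o(\eps)$. Let $u_1,\dots,u_4$ be independent copies of $u=\sign(Jh)\min(|J|,|h|)$, and let $\xi_1,\dots,\xi_4$ be uniform signs. Up to terms that do not involve the signs, the integrand for four edge messages is $|\sum_i\xi_iu_i|$. Expand $a^4$ and apply Lemma \ref{lem:app}(iii). The sum $\sum_{S\subset[4]}(-1)^{|S|}\indi\{A\cap S\ne\emptyset\}$ equals $-1$ if $A=[4]$ and vanishes otherwise. Hence
\[
\|a^2\|^2=-f(a^4)=\frac\eps2\,\e\,\Theta(u_1,\dots,u_4)^2+O(\eps^2),\qquad \Theta=\e_\xi\,\xi_1\xi_2\xi_3\xi_4\Bigl|\sum_{i\le4}\xi_iu_i\Bigr| .
\]
So the continuous function $\Theta$ vanishes on the support of $(u_1,\dots,u_4)$. A direct computation gives $\Theta(s,s,s,s)=-|s|/2$. Thus $u=0$ almost surely, and $\mu=\delta_0$. This contradicts Lemma \ref{lem:para}.
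\end{proof}

The next two proofs use the interpolation of \cite{FL,PT}, which we recall. Let $\beta<\infty$ and fix a state $\mu$. For $t\in[0,1]$, keep each edge of $H_N$ with probability $t$, and call the result $H_{N,t}$. Attach to each site $i$ a Poisson number, with mean $(1-t)d$, of independent edge messages $w^{i,l}$ evaluated on the cascade. Let $\la\cdot\ra_t$ be the average over pairs $(\sigma,\alpha)$ with weights proportional to
\[
v_\alpha\exp\beta\Bigl(H_{N,t}(\sigma)+\sum_{i,l}(w^{i,l}_{\sigma_i})^\alpha\Bigr).
\]
The free energy of this system is $\vx(\mu)$ at $t=0$ and $F_N$ at $t=1$. By (R3), the distribution of $\tau$ does not depend on $t$. Differentiating in the Poisson means and expanding the logarithms as in \eqref{eq:edge} gives
\begin{equation}\label{eq:sum}
\px(\mu)-F_N=\frac d{2\beta}\sum_{n\ge1}c_n\int_0^1\e\bigl\la(R_{1,\dots,n}-Q_n(\mu))^2\bigr\ra_t\,dt,
\end{equation}
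where $R_{1,\dots,n}=N^{-1}\sum_i\sigma_i^1\cdots\sigma_i^n$. Both \eqref{eq:edge} and \eqref{eq:sum} also hold for $J\equiv-1$, and then too $c_n\ge0$.

\begin{proof}[\bf Proof of Proposition \ref{prop:gibbs}]
By the spin flip symmetry we may take $u\ge0$. Let $A=\{|R_{1,2}-u|<\eps\}$. By Theorem \ref{th:frsb}, the number $c=\Leb\{x:|q(x)-u|<\eps/2\}$ is positive. Fix $\delta\in(0,1)$ and take $\mu$ far along a minimizing sequence. Then $\p(|Q_2(\mu)-u|<\eps/2)\ge3c/4$. If $\Delta(\mu)$ is small enough, then by \eqref{eq:MP} and the term $n=2$ of \eqref{eq:sum}, for every large $N$ there is $t\in[1-\delta,1]$ such that
\[
\e\bigl\la\indi\{|R_{1,2}-Q_2(\mu)|\ge\eps/2\}\bigr\ra_t\le c/4 .
\]
For this $t$ we have $\e\la\indi_A\ra_t\ge c/2$. Hence $\la\indi_A\ra_t\ge c/4$ with probability at least $c/4$.

Let $\Pi$ be the number of deleted edges plus the number of attached messages. It is Poisson with mean at most $3\delta dN/2$. The interpolating energy differs from $H_N(\sigma)$ by at most $\Pi$, uniformly in $(\sigma,\alpha)$. So $\la\indi_A\ra_t\le e^{4\beta\Pi}G_N^{\otimes2}(A)$. It follows that for large $N$,
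\[
\p\bigl(N^{-1}\log G_N^{\otimes2}(A)\ge-8\beta d\delta\bigr)\ge c/8 .
\]
Adding one edge changes $\log G_N^{\otimes2}(A)$ by at most $4\beta$. By the Poincar\'e inequality for Poisson processes, its variance is $O(N)$. So $N^{-1}\log G_N^{\otimes2}(A)\ge-9\beta d\delta$ with probability tending to one. Since $\delta$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor:cut}]
We compare the functional for $J\equiv-1$ with the one for uniform $J\in\{-1,1\}$, which we write without a superscript. Let $b$ be the law of the edge message of $\mu$ for $J\equiv-1$, and let $g=e^{d(b-1)/2}$. Then $K\mu=(b+\bar b)/2$, and
\[
\vx^{\rm af}(\mu)-\vx(\mu)=f(g^2)-f(g\bar g)=\tfrac12\|g-\bar g\|^2\ge0 .
\]
By \eqref{eq:edge}, $\ex^{\rm af}(\mu,\mu)\le\ex(\mu,\mu)$, and this persists at $\beta=\infty$. Hence $\px^{\rm af}(\mu)\ge\px(\mu)$. Multiplying $h$ by a uniform sign of level $0$ leaves $\px$ unchanged and makes the two functionals equal. So $\px^{\rm af}_k=\px_k$ for every $k$.

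Letting $\beta\to\infty$ in \eqref{eq:sum} with $\mu$ fixed, and then using Theorem \ref{th:inf}, we get $F_N^{\rm af}\le\px_*<\px_k^{\rm af}$ at $\beta=\infty$. It remains to note that $\e\,\mathrm{MC}_N/N=d/4+F_N^{\rm af}/2$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th:reg}]
Now $\psi(z)=z^d$, and the hypothesis of Lemma \ref{lem:para} becomes $(d-1)\e\theta^2>1$. In the proofs of Theorems \ref{th:frsb} and \ref{th:inf}, the Poisson form of $\psi$ was used only to obtain \eqref{eq:four}. Assume \eqref{eq:H} and drop the index $n$.

Let $d=2r\ge4$. By \eqref{eq:der}, $p^{(4)}(t)=-\psi^{(4)}(1)\|a^2b_t^{r-2}\|^2$. So \eqref{eq:herm} gives
\[
\int_0^1t^2(1-t)^2\,\|a^2(b_0+ta)^{r-2}\|^2\,dt=o(\eps).
\]
The expression inside the seminorm is a polynomial in $t$ whose coefficient of $t^{r-2}$ is $a^r$. This coefficient is the integral of the polynomial against $t^2(1-t)^2$ times a fixed real polynomial. By the Cauchy--Schwarz inequality, $\|a^r\|^2=o(\eps)$. For $j\ge2$, Lemma \ref{lem:rp} gives
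\[
\|a^j\|^2=(a^{j-1},a^{j+1})\le2^{j-2}[\eta]\,\|a^{j+1}\| .
\]
Since $[\eta]^2=O(\eps)$, downward induction on $j$ yields $\|a^2\|^2=o(\eps)$. This is Proposition \ref{prop:sq}, and the rest of the argument is unchanged.

Let $d=3$ and $\beta<\infty$. Then $p$ is a polynomial of degree at most three, and $p(0),p(1),p'(0),p'(1)$ are $o(\eps)$. Hence $p(1/2)=o(\eps)$. Put $\zeta=\Phi\mu_0-2\Phi\mu_{1/2}+\Phi\mu_1$. Since $\mu_0-2\mu_{1/2}+\mu_1=0$, Lemma \ref{lem:cav} gives $[\zeta]^2=o(\eps)$. Moreover,
\[
Q_A(\zeta)=Q_A\bigl(b_0^2-2b_{1/2}^2+b_1^2\bigr)=\tfrac12Q_A(a^2).
\]
By \eqref{eq:norms}, this proves \eqref{eq:Qsmall} for even $|A|$. For odd $|A|$ we have $Q_A(a^2)=0$, because $a^2$ is invariant under the involution. The proof of Theorem \ref{th:rigid} used Proposition \ref{prop:sq} only through \eqref{eq:Qsmall}. So Theorem \ref{th:rigid} holds, and with it Theorems \ref{th:frsb} and \ref{th:inf} for $\beta<\infty$.
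\end{proof}

\appendix

\section{Appendix}

Let $X$ be a function of finitely many independent variables, with $|X|\le M$. Assign to each variable a parameter in $[0,Y]$, and let $y$ be the vector of these parameters. Define $\tx_yX$ by integrating out the variables in decreasing order of their parameters. A variable with parameter $t$ is integrated by the map
\[
\Gamma(t,U)=t^{-1}\log\e e^{tU},\qquad \Gamma(0,U)=\e U .
\]
The order among variables with equal parameters does not matter, so this agrees with \eqref{eq:T}. Below, $B$ denotes constants of the form $Ce^{CM}$, where $C$ depends only on $Y$.

\begin{lemma}\label{lem:app}
\begin{enumerate}
\item[(i)] $|\tx_yX-\tx_{y'}X|\le B\|y-y'\|_\infty$.
\item[(ii)] Suppose that $y+z$ and $y-z$ have entries in $[0,Y]$ and are both nondecreasing in some enumeration of the variables. Then
\[
|\tx_{y+z}X+\tx_{y-z}X-2\tx_yX|\le B\|z\|_\infty^2 .
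\]
\item[(iii)] Suppose that the variables include uniform signs $\xi_1,\dots,\xi_r$, and fix the parameters of the others. For $S\subset[r]$, let $\tx^S$ be the value of $\tx X$ when the signs in $S$ have parameter $\eps\le Y$ and the remaining signs have parameter $0$. Let $X^t$ be the result of integrating out the variables, other than the signs, whose parameters exceed $t$. Put $\widehat{X^t}(A)=\e_\xi X^t\prod_{i\in A}\xi_i$. Then
\[
\Bigl|\tx^S-\tx^\emptyset-\frac12\int_0^\eps\sum_{A:\,A\cap S\ne\emptyset}\e\,\widehat{X^t}(A)^2\,dt\Bigr|\le B\eps^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\e^t$ and $\Var^t$ denote the mean and variance under the density proportional to $e^{tU}$. Then $\Gamma(t,U)=\int_0^1\e^{st}U\,ds\le\e^tU$, and
\begin{equation}\label{eq:dG}
\partial_t\Gamma(t,U)=\int_0^1s\Var^{st}(U)\,ds .
\end{equation}
Similarly, $\partial_t^2\Gamma$ is an integral of third central moments. If $|U|\le M$, all these densities are comparable up to a factor $B$. Hence $|\partial_t\Gamma|+|\partial_t^2\Gamma|\le B\Var^t(U)$.

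Enumerate the variables so that $y_1\le\dots\le y_n$, and let $X_j$ be the result of integrating out those after the $j$th. Let $\tilde\e$ be the expectation with conditional densities $e^{y_j(X_j-X_{j-1})}$. Write $\tilde\e_j$, $\Var_j$ and $\Cov_j$ for the corresponding operations in the $j$th variable. Move the parameters with constant velocity $z$, where $\|z\|_\infty\le1$, over an interval on which their order is preserved. With primes denoting derivatives along this path, we have $X_n'=X_n''=0$ and
\begin{align*}
X_{j-1}'&=\tilde\e_jX_j'+z_j\,\partial_t\Gamma(y_j,X_j),\\
X_{j-1}''&=\tilde\e_jX_j''+y_j\Var_j(X_j')+2z_j\Cov_j(X_j,X_j')+z_j^2\,\partial_t^2\Gamma(y_j,X_j).
\end{align*}
Under $\tilde\e$, the sequence $X_j+M$ is a submartingale with values in $[0,2M]$. Therefore
\[
\Var_j(X_j)\le\tilde\e_j(X_j+M)^2-(X_{j-1}+M)^2 .
\]
Summing, we see that the conditional expectation of $\sum_{j>i}\Var_j(X_j)$ given the first $i$ variables is at most $4M^2$. The first recursion now gives $|X_i'|\le B$ for every $i$. It also gives
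\[
\Var_j(X_j')\le\tilde\e_j(X_j')^2-(X_{j-1}')^2+B\Var_j(X_j),
\]
so that $\tilde\e\sum_j\Var_j(X_j')\le B$. The second recursion then gives $|X_0''|\le B$, which proves (ii). Along the segment from $y$ to $y'$, the order changes finitely many times and $\tx X$ is continuous. So (i) follows from $|X_0'|\le B$.

For (iii), give the signs in $S$ a common parameter $t\in(0,\eps)$ that differs from all other parameters. The derivative of $\tx X$ in $t$ is $\tilde\e\,\partial_t\Gamma(t,X^t)$, where $\Gamma$ acts on these signs as a block. On the variables with parameters below $t$, the density of $\tilde\e$ is $\exp\sum_{y_j<t}y_j(X_j-X_{j-1})$. Summation by parts shows that it lies between $e^{-2tM}$ and $e^{2tM}$. The densities in \eqref{eq:dG} obey the same bounds. So the derivative differs by at most $Bt$ from one half of the expected untilted variance of $X^t$ in the signs of $S$. By Parseval's identity, this expected variance is $\sum_{A\cap S\ne\emptyset}\e\,\widehat{X^t}(A)^2$. Integrating in $t$ completes the proof.
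\end{proof}

\end{document}
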